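\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Mab}{M}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\scH}{\mathcal{H}}
\newcommand{\scE}{\mathcal{E}}
\newcommand{\scF}{\mathcal{F}}
\newcommand{\scS}{\mathcal{S}}
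\newcommand{\scV}{\mathcal{V}}
\newcommand{\scY}{\mathcal{Y}}
\newcommand{\scZ}{\mathcal{Z}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\uchi}{\underline{\chi}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Harder-Narasimhan strata and extremal manifolds]{Harder-Narasimhan strata and moduli of extremal K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Calabi functional has a Harder-Narasimhan theory on the locus where its infimum is attained in a smooth limit. This locus is a finite union of Zariski locally closed strata in the stack of polarised manifolds. Each manifold in a stratum has a unique extremal limit and a canonical optimal test configuration, which varies algebraically in families.

The extremal manifolds themselves, whose automorphism groups need not be reductive, are the points of a quasi-projective moduli space on which the relative CM line bundle is ample. In particular, a fibration whose fibres are extremal with constant Calabi energy has an algebraic moduli map.
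\end{abstract}

\maketitle

\section{Introduction}

A holomorphic vector bundle over a compact Riemann surface need not carry a Hermite-Einstein metric, but it always has a Harder-Narasimhan filtration. This filtration computes the infimum of the Yang-Mills functional. The bundles of a given type form a locally closed stratum in any algebraic family, and the critical points in each stratum, which are direct sums of stable bundles, have a moduli space \cite{AB}. Donaldson proposed that the \emph{Calabi functional}
$$\Cal(\omega)=\frac{1}{L^n}\int_X(S(\omega)-\hat S)^2\omega^n,\qquad \omega\in c_1(L),$$
should organise polarised manifolds $(X,L)$ in the same way \cite{Don1}. Extremal metrics are the critical points, and test configurations take the place of filtrations. The purpose of this paper is to establish this picture wherever the infimum is attained without singularities forming.

Our motivation comes from fibrations. Dervan-Sektnan construct extremal metrics on fibrations whose fibres have constant scalar curvature K\"ahler (cscK) metrics, and their equation on the base is defined through the map to the moduli space of the fibres \cite{DS}. They ask about extremal fibres, and identify the missing moduli theory of extremal manifolds as the obstacle. Two difficulties are already visible for Hirzebruch surfaces, which are extremal in every K\"ahler class. They degenerate to one another, so extremal manifolds do not form a separated family. Their automorphism groups are usually not reductive, so the extremal vector field is only defined up to conjugacy, and it need not glue to a vector field on the total space of a family. Both difficulties are resolved by the strata.

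\subsection{The strata}

Let $\M$ be the stack of polarised manifolds of dimension $n\geq 2$ with a fixed Hilbert polynomial, where scalar automorphisms of the line bundle are ignored. Write $\Cal(X,L)$ for the infimum of the Calabi functional. We call $(X,L)$ \emph{extremal} if $c_1(L)$ contains an extremal metric; this metric then attains the infimum. A \emph{degeneration} of $(Y,L_Y)$ is a point in its closure in $\M$, and so is smooth.

\begin{definition}
An \emph{extremal limit} of $(Y,L_Y)$ is an extremal degeneration $(X,L)$ with $\Cal(X,L)=\Cal(Y,L_Y)$. We denote by $\scS_c\subset\M$ the set of manifolds which have an extremal limit and satisfy $\Cal(Y,L_Y)=c$.
\end{definition}

Thus a minimising sequence on $Y$ converges smoothly, modulo diffeomorphisms, to the extremal metric on $X$. The extremal vector field $\xi$ is rational, and we regard it as a $\C^*$-action by clearing denominators once and for all. Let $\scZ_c$ consist of the polarised manifolds with a $\C^*$-action $\xi$ which degenerate equivariantly to an extremal manifold with Calabi energy $c$ and extremal vector field $\xi$.

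\begin{theorem}\label{intro:strata}
\begin{enumerate}[(i)]
\item The set $\scS_c$ is Zariski locally closed, and is empty for all but finitely many $c$. Its closure meets $\scS_{c'}$ only if $c'\geq c$.
\item A manifold lies in $\scS_c$ if and only if it has a test configuration with central fibre in $\scZ_c$. This test configuration is unique, and attains Donaldson's lower bound for the Calabi functional. The extremal limit is unique up to isomorphism.
\item The locus $\scZ_c$ is open in the stack of polarised manifolds with a $\C^*$-action. The stack of test configurations with central fibre in $\scZ_c$ maps to $\M$ by a locally closed immersion with image $\scS_c$.
\end{enumerate}
\end{theorem}

\noindent Part (iii) says that $\scS_c$ is a $\Theta$-stratum with centre $\scZ_c$ in an open substack of $\M$, in the language of Halpern-Leistner \cite{HL}. When $c=0$, uniqueness of the limit is a theorem of Chen-Sun \cite{CS}. Optimal destabilising objects for the Calabi functional were constructed by Sz\'ekelyhidi for toric varieties \cite{Sz3} and by Xia as geodesic rays \cite{Xia}. For Fano varieties there is an algebraic theory of two-step degenerations associated with the K\"ahler-Ricci flow \cite{BLXZ}, which uses the minimal model program in a way that has no counterpart for general polarisations.

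\subsection{Moduli of extremal manifolds}

Our second result constructs the moduli spaces of critical points.

\begin{theorem}\label{intro:moduli}
The stack $\scZ_c$ has a good moduli space $\mathsf M_c$, which is a quasi-projective scheme. Its closed points are the isomorphism classes of extremal manifolds in $\M$ with Calabi energy $c$. The relative CM line bundle descends to an ample $\Q$-line bundle on $\mathsf M_c$.
\end{theorem}

\noindent The relative CM line bundle is defined in Section \ref{sec:centres}. Analytic moduli spaces were constructed by Fujiki-Schumacher and Dervan-Naumann for cscK manifolds \cite{FS,DN}, and by Inoue for K\"ahler-Ricci solitons \cite{Inoue}; see \cite{ZZ} for algebraic structures on certain moduli of cscK surfaces. The points of $\mathsf M_0$ are those of the Dervan-Naumann space. Our main interest is in $c>0$, where we know of no earlier general construction even as a complex space. Together the two theorems give the moduli theory needed for fibrations.

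\begin{corollary}\label{intro:fibrations}
Let $\pi:(X,H)\to B$ be a smooth polarised fibration over an algebraic variety, with extremal fibres of dimension at least two. The function $b\mapsto\Cal(X_b,H_b)$ is constructible and upper semicontinuous. Suppose it is a constant $c$. Then:
\begin{enumerate}[(i)]
\item $\pi$ has a canonical degeneration, over $B$, to a smooth fibration $\pi_0$ with the same fibres, on which the extremal vector fields glue to a $\C^*$-action;
\item there is an algebraic moduli map $q:B\to\mathsf M_c$, with $q(b)=q(b')$ exactly when the two polarised fibres are isomorphic;
\item the relative CM line bundle of $\pi_0$ is the pullback by $q$ of an ample $\Q$-line bundle.
\end{enumerate}
\end{corollary}

The strata do not cover $\M$ in general, and we make no claim about singular limits or compactness. Nor do we address the existence of metrics on the total space of $\pi$.

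The proof replaces the Calabi functional by a problem in finite dimensional geometric invariant theory, and then follows Kempf and Kirwan \cite{Kempf,Kirwan}. The CM line bundle is not ample on the Hilbert scheme, so we build a different embedding from the moduli space of stable pairs $(X,\theta D)$, with $D\in|kL|$ and $\theta$ small. Its Hilbert-Mumford weights approximate the Mabuchi functional from the side we need. An approximation is not enough in the presence of automorphisms, and we correct the linearisation to be exactly the CM line bundle using Hodge bundles of cyclic covers and resultants.

The use of positivity of direct images in invariant theory goes back to Viehweg \cite{Vie}, and the use of resultants to express K-energy to Paul \cite{Paul}. The leading term of our weight is a form of the quantised Mabuchi functional of Darvas-Zhang \cite{DZ}. The deepest input is the Yau-Tian-Donaldson theorem for extremal metrics in the preprint \cite{BJ3} of Boucksom-Jonsson, stated below as Theorem \ref{thm:ytd}.

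\vspace{4mm}\noindent{\bf Outline:} Section \ref{sec:prelim} states the results we quote. Section \ref{sec:uniform} shows that all extremal manifolds in $\M$ satisfy one stability inequality. We construct the embedding in Section \ref{sec:covariants} and estimate its weights in Section \ref{sec:weights}. The main results are proved in Section \ref{sec:strata}.

\vspace{4mm}\noindent{\bf Notation:} We write line bundles additively, and set $K=K_X$, $V=L^n$ and $N_m=h^0(mL)$. By Matsusaka's theorem $\M$ has finite type, and we work on one connected component at a time. Fix $k_0$ such that, for $m\geq k_0$, the bundles $mL$ and $mL\pm K$ are very ample with no higher cohomology on every member of $\M$. The letter $C$ denotes a positive constant independent of the manifold and of the parameters $t$ and $k$ introduced below.

\section{Preliminaries}\label{sec:prelim}

\subsection{Non-Archimedean potentials}

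A \emph{norm} $\chi$ on a finite dimensional vector space is given by a basis $s_i$ and rational \emph{weights} $\lambda_i$, through $\chi(\sum z_is_i)=\min\{\lambda_i: z_i\neq0\}$. We write $\bar\chi$ for the mean of the weights, and $|\chi|=\max_i\lambda_i-\bar\chi$. A norm on $H^0(mL)$ defines a \emph{Fubini-Study potential} of level $m$,
$$\FS(\chi)(v)=m^{-1}\max_i(\lambda_i-v(s_i)),$$
on the Berkovich space $X^{\rm an}$ of semivaluations $v$. Its supremum is $m^{-1}\max\lambda_i$, attained at the trivial valuation. These are the potentials of ample test configurations.

Intersection numbers on compactified test configurations define the energy pairing, and in particular $E_L(\phi)=(L,\phi)^{n+1}/((n+1)L^n)$. We write $E=E_L$ and $J=\sup-E$. Let $\scE^1$ be the space of potentials of finite energy, $\MA$ the Monge-Amp\`ere operator, normalised to have mass one, and $A$ the log discrepancy. We use the following facts from \cite{BJ1,BJ2}, and from \cite[Section 5]{BBJ} for (P4).

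\begin{enumerate}[(P1)]
\item The energy of a probability measure is $\|\mu\|_L=\sup_\phi(E_L(\phi)-\int\phi\,d\mu)$, the supremum being over Fubini-Study potentials. If $\|\mu\|=\|\mu\|_L$ is finite, then $\mu=\MA(\phi_\mu)$ for some $\phi_\mu\in\scE^1$, unique up to a constant, which attains the supremum. The quantity
$$J_\mu(\phi)=\|\mu\|-E(\phi)+\textstyle\int\phi\,d\mu$$
is comparable to $I(\phi,\phi_\mu)$, where $I$ is symmetric and satisfies the triangle inequality up to a factor. Also $I(\phi,0)$, $J(\phi)$ and $\|\MA(\phi)\|$ are comparable. All these constants depend only on $n$.
\item The function $A$ is the supremum of an increasing net of piecewise linear functions, defined by the relative log canonical divisors of simple normal crossing test configurations. We set $\Ent(\mu)=\int A\,d\mu$.
\item If $\sup\phi=0$, any pairing of $n+1$ terms taken from $(L,\phi)$, $(L,0)$ and $(K,0)$ is bounded in absolute value by $CJ(\phi)$. The Mabuchi functional is
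$$\Mab(\phi)=\Ent(\MA(\phi))+R(\phi),\qquad R(\phi)=\tfrac{d}{dt}\big|_{t=0}E_{L+tK}(\phi).$$
\item There is an $m_0$ depending only on $n$ and $k_0$ with the following property. For a Fubini-Study potential $u$ with $\sup u=0$, the multiplier ideal of $mu$ defines a Fubini-Study potential $u_m\leq0$ of level $m+m_0$ with
$$u\leq u_m\leq (mu+A+1)/(m+m_0).$$
\end{enumerate}

\subsection{Extremal metrics and stability}

Let $T\subset\Aut(X,L)$ be a maximal torus, with space of rational cocharacters $N_\Q$. After lifting to $L$, each $\zeta\in N_\Q$ defines a norm $\chi_\zeta$ on $H^0(aK+bL)$ through its weights, and a potential $\phi_\zeta$. The norms $\chi_\zeta$ on the spaces $H^0(mL)$ are induced by a valuation, up to adding a multiple of $m$. Let $\scE^{1,T}$ be the space of $T$-invariant potentials, in which the invariant Fubini-Study potentials are dense.

An invariant norm is diagonal in a basis of eigenvectors, so we can form $\chi+\chi_\zeta$. The twist $\zeta\star\FS(\chi)=\FS(\chi+\chi_\zeta)$ extends to $\scE^{1,T}$, preserves $I$, and adds $E(\phi_\zeta)$ to $E$ and $\Mab(\phi_\zeta)$ to $\Mab$ \cite{Li,BJ3}. We set $J_T(\phi)=\inf_\zeta J(\zeta\star\phi)$, which is comparable to $\inf_\zeta I(\phi,\phi_\zeta)$.

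For norms on $H^0(mL)$ which are diagonal in a common basis, let $Q_m(\chi,\chi')$ be the covariance of the weights of $\chi/m$ and $\chi'/m$. An invariant Fubini-Study potential $\phi$ defines norms $\chi_\phi(s)=\inf_v(v(s)+m\phi(v))$ on $H^0(mL)$. The joint distributions of $(\chi_\phi/m,\chi_\zeta/m)$ converge to a measure on $\R^2$. The mean of its first coordinate is $E(\phi)$, and its covariance is the Futaki-Mabuchi pairing $Q(\phi,\zeta)$ \cite{Sz1}. We write $Q(\zeta,\zeta')=Q(\phi_\zeta,\zeta')$.

The \emph{extremal vector} $\xi\in N_\Q$ is defined by $\Mab(\phi_\zeta)+Q(\zeta,\xi)=0$ for all $\zeta$. If $(X,L)$ is extremal, then $\Cal(X,L)=Q(\xi,\xi)$. The relative Mabuchi functional $\Mab_\xi=\Mab+Q(\cdot,\xi)$ is invariant under twists. The estimates of \cite{BJ1,BJ2} for the energy pairing and for the metric $d_1$, with respect to which $Q(\cdot,\xi)$ is Lipschitz, give an $\alpha\in(0,1)$ depending only on $n$ such that
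\begin{equation}\label{eq:holder}
|R(\phi)-R(\phi')|+|Q(\phi,\xi)-Q(\phi',\xi)|\leq C\,I(\phi,\phi')^\alpha\max\{J(\phi),J(\phi')\}^{1-\alpha}.
\end{equation}
Here $C$ depends only on $n$, $k_0$ and the range of the weights of $\xi$.

\begin{theorem}[\cite{BJ3}, see also \cite{Li}]\label{thm:ytd}
The manifold $(X,L)$ is extremal if and only if there is a $\sigma>0$ such that $\Mab_\xi\geq\sigma J_T$ on $\scE^{1,T}$.
\end{theorem}

\subsection{Deformations of extremal manifolds}

Part (i) of the following is due to Rollin-Simanca-Tipler \cite{RST}. Part (ii) is the relative form, due to Rollin-Tipler \cite{RT}, of the deformation theory of Br\"onnle, Sz\'ekelyhidi and Ortu \cite{Br,Sz2,Ortu}.

\begin{theorem}\label{thm:deform}
Let $(X,L)$ be extremal.
\begin{enumerate}[(i)]
\item A sufficiently small deformation of $(X,L)$ to which the action of $T$ extends is extremal.
\item A sufficiently small deformation to which the action of $\xi$ extends degenerates $\xi$-equivariantly to an extremal manifold with extremal vector $\xi$.
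\end{enumerate}
\end{theorem}

We also use the Kuranishi slice on which these results are based \cite{Sz2,CS,RT}. Let $\omega$ be the extremal metric, $J_0$ the complex structure, and $\mathcal J$ the space of $\omega$-compatible almost complex structures. There is a holomorphic map $\Psi$ from a ball in a finite dimensional space $\tilde H^1\subset T_{J_0}\mathcal J$ to $\mathcal J$, with $\Psi(0)=J_0$ and with derivative the inclusion. It is equivariant for the circle generated by $\xi$, and the derivative of the scalar curvature vanishes on $\tilde H^1$. The integrable locus carries an equivariant family of polarised manifolds, which is a complete deformation of $(X,L)$.

\subsection{Stable pairs}

\begin{theorem}\label{thm:ksba}
\begin{enumerate}[(i)]
\item Stable pairs $(X,\Delta)$ of fixed dimension, volume and rational coefficients form a proper Deligne-Mumford stack with projective coarse space \cite{Kol}. The Deligne pairing $\langle(K+\Delta)^{n+1}\rangle$ is ample on it \cite{PX}.
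\item For a family $f$ of stable varieties, $R^nf_*\scO$ is locally free and commutes with base change \cite{KK}. Over a smooth projective curve, its dual $f_*\omega_f$ is nef \cite{Fuj}.
\end{enumerate}
\end{theorem}

\section{Stability in families}\label{sec:uniform}

The constant $\sigma$ in Theorem \ref{thm:ytd} could in principle tend to zero towards the boundary of $\M$. The goal of this section is to rule this out. Compare \cite{BL} in the Fano case, and \cite{Don2,Der} for cscK manifolds with discrete automorphism group.

\begin{proposition}\label{prop:generic}
Consider a family of polarised manifolds over a smooth irreducible variety $S$, with a fibrewise action of a torus $T$ which is maximal in every fibre. If one fibre is extremal, then there is a $\sigma>0$ such that $\Mab_\xi\geq\sigma J_T$ on all fibres over a dense Zariski open subset of $S$.
\end{proposition}

\begin{proof}
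The weights of $T$ on $H^0(mL)$ are constant on $S$, and hence so is $\xi$. Let $F\subset\C$ be a countable algebraically closed field over which all the data are defined. By Theorem \ref{thm:deform} (i) and Baire's theorem, some extremal fibre lies over a point $s$ which is generic over $F$.

Suppose the conclusion fails. Choose points $s_j$ which eventually avoid each proper subvariety defined over $F$, and invariant potentials $\phi_j$ on the fibres $X_j$ with $\Mab_\xi(\phi_j)<J_T(\phi_j)/j$. By \eqref{eq:holder} and twist invariance, $\Mab_\xi\geq-CJ_T$, so $J_T(\phi_j)>0$. After twisting and scaling we have $J_T(\phi_j)=1$ and $J(\phi_j)\leq2$. The measures $\mu_j=\MA(\phi_j)$ then have bounded energy and entropy.

Fix a non-principal ultrafilter on $\mathbb N$, along which all limits will be taken. The ultrapower $\mathbb K$ of $\C$ is algebraically closed and has the cardinality of $\C$. The point $(s_j)\in S(\mathbb K)$ is generic over $F$, so some isomorphism $\mathbb K\cong\C$ over $F$ carries it to $s$. Thus the fibre $X_\infty$ over $(s_j)$ satisfies the inequality of Theorem \ref{thm:ytd}. Any finite collection of algebraic data on $X_\infty$ is represented by data on $X_j$ for almost all $j$, with the same intersection numbers and equivariant Hilbert polynomials.

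In particular, a piecewise linear function $f$ on $X_\infty^{\rm an}$, given by a vertical divisor on a test configuration, is represented by functions $f_j$. If $f\geq0$ then $f_j\geq0$, since this means that the divisor is effective. Piecewise linear functions are dense in the continuous functions, so $f\mapsto\lim\int f_j\,d\mu_j$ defines a probability measure $\mu$. By (P1) and (P2),
\begin{equation}\label{eq:lsc}
\|\mu\|\leq\lim\|\mu_j\|,\qquad\Ent(\mu)\leq\lim\Ent(\mu_j).
\end{equation}

We next approximate the $\phi_j$ at a fixed level. Choose invariant Fubini-Study potentials $u_j$ with $\sup u_j=0$ and $J_{\mu_j}(u_j)\leq1/j$. Then $E(u_j)$ and $\int u_j\,d\mu_j$ are bounded. Since the entropy is bounded, the invariant potentials $u_{j,m}$ given by (P4) satisfy
$$E(u_{j,m})\geq-C,\qquad J_{\mu_j}(u_{j,m})\leq 1/j+C/m.$$

For fixed $m\geq k_0$, we claim that the weights defining $u_{j,m}$ can be taken bounded in $j$. Put $l=m+m_0$, and let $\lambda\leq0$ be the largest number such that the sections of weight at least $\lambda$ have no base point. Raising smaller weights to $\lambda$ does not change $u_{j,m}$. The sections of weight greater than $\lambda$ vanish at some point, with ideal $\mathfrak m$, so
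$$u_{j,m}(v)\leq l^{-1}\max\{-v(\mathfrak m),\lambda\}.$$
The right hand side is a Fubini-Study potential, as $lL$ is very ample, and its energy is $\lambda/((n+1)l^{n+1}V)$. This bounds $\lambda$, proving the claim.

Round the weights up to integers, which changes $u_{j,m}$ by at most $1/m$. They are then independent of $j$ along the ultrafilter, so the $u_{j,m}$ represent an invariant Fubini-Study potential $u_m$ on $X_\infty$. By \eqref{eq:lsc},
$$J_\mu(u_m)\leq\lim J_{\mu_j}(u_{j,m})\leq C/m.$$
Hence $\phi_\mu\in\scE^{1,T}$, and both $I(\phi_\mu,u_m)$ and $\lim I(\phi_j,u_{j,m})$ are at most $C/m$. The functionals $R$ and $Q(\cdot,\xi)$ agree on $u_m$ and $u_{j,m}$ for almost all $j$. Letting $m\to\infty$ in \eqref{eq:holder}, and using \eqref{eq:lsc}, gives $\Mab_\xi(\phi_\mu)\leq\lim\Mab_\xi(\phi_j)\leq0$.

It follows that $J_T(\phi_\mu)=0$. Given $\epsilon>0$, choose $\zeta\in N_\Q$ with $I(\phi_\mu,\phi_\zeta)<\epsilon$. Since $I(u_m,\phi_\zeta)=I(u_{j,m},\phi_\zeta)$ for almost all $j$, we obtain $\lim I(\phi_j,\phi_\zeta)\leq C(\epsilon+1/m)$. This contradicts $J_T(\phi_j)=1$.
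\end{proof}

\begin{corollary}\label{cor:uniform}
The extremal manifolds form a constructible subset of $\M$. They are the fibres of finitely many families as in Proposition \ref{prop:generic}, and they all satisfy $\Mab_\xi\geq\sigma J_T$ with the same $\sigma>0$.
\end{corollary}

\begin{proof}
Take an irreducible subvariety of an atlas of $\M$. A maximal torus of the geometric generic fibre spreads out, after a dominant quasi-finite base change, to a torus which is maximal in every fibre. By Proposition \ref{prop:generic} and Theorem \ref{thm:ytd}, over a dense open subset either no fibre is extremal, or all are, with a common $\sigma$. Noetherian induction completes the proof.
\end{proof}

In particular, only finitely many collections of torus weights occur on extremal manifolds. The constant in \eqref{eq:holder}, and all estimates involving only those weights, are therefore uniform.

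\section{Covariants}\label{sec:covariants}

\subsection{Frames and weights}

Set $G_j=jk_0L$ for $1\leq j\leq2n+3$, and extend this to a list $G_1,\dots,G_p$ by adding the bundles $K+bL$ with $k_0\leq b\leq k_0+n+1$. Throughout, $k$ is a multiple of $k_0$ which is larger than $(2n+3)k_0$.

Let $\scH$ parametrise members of $\M$ together with projective frames of $H^0(kL)$ and of each $H^0(G_i)$. As $L$ is a difference of two of the $G_i$, this is a locally closed subscheme of the Hilbert scheme of a product of projective spaces. We have $\M=[\scH/\Gamma]$, with $\Gamma$ a product of projective linear groups.

A \emph{tuple} at $x\in\scH$ is a collection $\uchi=(\chi,\chi_1,\dots,\chi_p)$ of norms on these spaces, each taken up to an additive constant. We write $\|\chi\|=|\chi|/k$. A tuple induces a non-Archimedean absolute value on each representation of $\Gamma$, under the convention that a basis vector of weight $\lambda$ has absolute value $e^{-\lambda}$.

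\begin{definition}
A \emph{covariant} is a $\Gamma$-equivariant morphism $\Phi:\scH\to\pr(W)$ to the lines in a representation. Its \emph{class} is $\Phi^*\scO(1)\in\Pic(\M)_\Q$. Its \emph{weight} $w(x,\uchi)$ is the logarithm of the absolute value of a vector $\hat x$ spanning $\Phi(x)$.
\end{definition}

Classes and weights add under tensor products. We also allow formal positive rational multiples of covariants. The weight is homogeneous in $\uchi$, and is bounded by a multiple of $\|\chi\|+\sum|\chi_i|$ depending only on $W$.

To compute classes, we pass to the $\C^*$-gerbe $\widetilde\M\to\M$, whose universal family $\pi$ carries a line bundle $L$. Then $\Pic(\M)_\Q$ consists of the classes on which scalars act trivially, so it is isomorphic to $\Pic(\widetilde\M)_\Q$ modulo the Deligne pairing $\langle L^{n+1}\rangle$. We work in this quotient. The \emph{CM class} is $\Lambda=V^{-1}\langle K,L^n\rangle$, and we put
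$$\delta(G)=\det\pi_*G/h^0(G),\qquad\delta_k=\delta(kL)/k.$$

By Knudsen-Mumford, $\det R\pi_*(mL)$ is a polynomial in $m\in\mathbb Z$ of degree at most $n+1$, with leading coefficient $\langle L^{n+1}\rangle/(n+1)!$ \cite{KM}. Let $\mathcal D$ be the span of its coefficients. Then $\delta_k=O(1/k)$ in $\mathcal D$. By Serre duality, the $n+2$ classes $\delta(K+bL)$ from our list span $\mathcal D$. Let $\scE$ be the finite dimensional space spanned by $\mathcal D$ and the classes $\langle K^j,L^{n+1-j}\rangle$. Error terms for classes will always lie in $\scE$.

Let $\scV=\pi_*(kL)$. Suppose we have finitely many polynomials of degree $d$ on the fibres of $\scV$, with values in a line bundle $\mathcal A$, which do not all vanish identically on any fibre. Twisting by a power of $\det\scV$, they define a covariant of class $\mathcal A-d\delta(kL)$. If $\chi$ has basis $s_i$ and integer weights $\lambda_i$, set
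\begin{equation}\label{eq:generic-section}
s_\tau=\sum_iz_i\tau^{-\lambda_i}s_i,\qquad z_i\in\C\text{ general}.
\end{equation}
The weight of this covariant is $\max_F(-\ord_\tau F(s_\tau))-d\bar\chi$, where $F$ runs over the polynomials. The same construction applies to polynomials in several sections.

\begin{lemma}\label{lem:norms}
Let $\chi$ be a norm on $H^0(kL)$ with largest weight zero, and put $\phi=\FS(\chi)$.
\begin{enumerate}[(i)]
\item $J(\phi)\leq C\|\chi\|$.
\item For $0<\epsilon\leq1/k_0$ there is an integer $r$, independent of $X$, $k$ and $\chi$, such that $\phi\geq-r\|\chi\|-\epsilon A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose a finite map $f:X\to\pr^n$ with $f^*\scO(1)=k_0L$. Let $\chi^0$ be the restriction of $\chi$ to $H^0(\pr^n,\scO(k/k_0))$, whose dimension is at least $N_k/C$. Its weights are among those of $\chi$, which are non-positive, so $\bar\chi^0\geq C\bar\chi$. The Veronese embedding is Chow semistable \cite{Kempf}, which says that $E(\FS(\chi^0))\geq\bar\chi^0/k$, where we polarise $\pr^n$ by $k_0^{-1}\scO(1)$. Since $\phi\geq f^*\FS(\chi^0)$, we obtain $E(\phi)\geq-C\|\chi\|$.

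(ii) The subspace $\{\chi\geq-kr\|\chi\|\}$ has codimension at most $N_k/r$. The bundle $kL$ generates $\lfloor\epsilon k\rfloor$-jets, which form a space of dimension at least $(\epsilon k)^n/n!$. So for $r$ large, at each point the subspace contains a section $s$ of multiplicity at most $\epsilon k$. Choose the point in the centre of a valuation $v$. The log canonical threshold is at least the inverse of the multiplicity, so $v(s)\leq\epsilon kA(v)$. Now use $k\phi(v)\geq\chi(s)-v(s)$.
\end{proof}

\subsection{Covariants from stable pairs}

Let $\scV^\circ\subset\scV$ consist of the sections whose divisor has at worst ordinary double points. Its complement has codimension at least two in every fibre, by the existence of Lefschetz pencils.

Suppose $f:\scV^\circ\to\mathcal N$ is a morphism to a proper Deligne-Mumford stack with an ample $\Q$-line bundle $\mathcal B$. Suppose also that $f^*\mathcal B$ is the pullback of a class $\mathcal A$ on $\widetilde\M$, on which scalars act with weight $e$. For $a$ large and divisible, a basis of sections of $a\mathcal B$ pulls back to $\scV^\circ$. These sections extend to $\scV$ by Hartogs' theorem, which applies over a non-reduced base because the fibres are smooth. They are polynomials of degree $ae/k$, by invariance under scalars. Dividing by $a$, we obtain a covariant of class $\mathcal A-e\delta_k$.

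To find its weight, extend the arc $f(s_\tau)$ over $\tau=0$, after a base change if necessary. The pullback of $\mathcal B$ is then a lattice in $\mathcal A_X((\tau))$, generated by $\tau^{-\ell}$ for some rational number $\ell$ which we call its \emph{degree}. The chosen sections generate $a\mathcal B$ at the limit point, so the weight is
\begin{equation}\label{eq:lattice}
\ell-e\bar\chi/k.
\end{equation}

We compute $\ell$ on a resolution. Normalise the largest weight of $\chi$ to be zero and put $\phi=\FS(\chi)$. After multiplying $\chi$ by a positive integer, semistable reduction gives a test configuration $\scY\to X\times\C$ with smooth total space and reduced normal crossing central fibre, on which the ideal generated by the $\tau^{-\lambda_i}s_i$ is invertible. We take it $T$-equivariant if $\chi$ is invariant. Let $v_F$ be the valuation on $X$ associated with a component $F$ of $\scY_0$. Then
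\begin{equation}\label{eq:resolution}
\operatorname{div}(s_\tau)=D-\sum_Fk\phi(v_F)F,\qquad K_\scY=K_{X\times\C}+\sum_FA(v_F)F.
\end{equation}
By Bertini's theorem, $D$ is smooth and $D+\scY_0$ has normal crossings near $\tau=0$.

\begin{proposition}\label{prop:main-covariant}
Let $t<1/k_0$ be a positive rational number, let $k\geq t^{-2}$, and put $L_t=L+tK$. There is a covariant of class $t\Lambda+O(t^2)$ whose weight is
$$w_0(\chi)=E_{L_t}(\psi)-\bar\chi/k.$$
Here $\psi$ is a Fubini-Study potential for $L_t$, invariant if $\chi$ is, such that $\psi=\phi+tA$ on the support of its Monge-Amp\`ere measure.
\end{proposition}

\begin{proof}
Put $\theta=1/(tk)<1$. For $s\in\scV^\circ$, the pair $(X,\theta\operatorname{div}s)$ is klt, and its log canonical class is the ample class $t^{-1}L_t$. We apply the construction above to the moduli stack of stable pairs, with
$$\mathcal A=\frac{\langle L_t^{n+1}\rangle}{(n+1)L_t^n}=t\Lambda+O(t^2),\qquad e=1.$$

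The stable limit of the arc is the relative canonical model $\scY'$ of $(\scY,\scY_0+\theta D)$, which exists by \cite{BCHM}. By \eqref{eq:resolution},
$$t(K_{\scY/\C}+\theta D)\sim_\Q L_t+\sum_F(\phi+tA)(v_F)F.$$
The right hand side is equivariant, so $\scY'$ is a test configuration. The pushforward of this divisor is ample on $\scY'$, and we let $\psi$ be its potential. The Monge-Amp\`ere measure of $\psi$ is supported on the $v_F$ for which $F$ is not contracted, and there $\psi=\phi+tA$. The lattice is the Deligne pairing on $\scY'$, whose degree is $E_{L_t}(\psi)$. Now apply \eqref{eq:lattice}.
\end{proof}

\begin{proposition}\label{prop:hodge}
For $k_0\leq b\leq k_0+n+1$, there is a covariant of class $\delta(K+bL)+O(1/k)$ with weight at least $-C\|\chi\|$.
\end{proposition}

\begin{proof}
For $s\in\scV^\circ$, let $\tilde X_s=\{y^k=s\}$ be the cyclic cover of $X$ in the total space of $L$. It has $A_{k-1}$ singularities, which are canonical as $n\geq2$, and its canonical bundle is the pullback of $K+(k-1)L$. So we obtain a map to the stack $\mathcal N$ of stable varieties with an automorphism of order dividing $k$. This is closed in the inertia stack, hence finite over the stack of stable varieties.

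By Theorem \ref{thm:ksba} (ii), the eigenbundles of $(R^nf_*\scO)^*$ on $\mathcal N$ are nef. One of them, say $\mathcal W$, pulls back to $\pi_*(K+bL)$, where $u\in H^0(K+bL)$ corresponds to the form $u/y^b$. For rational $\eta>0$, the class
$$\mathcal B=\det\mathcal W/h^0(K+bL)+\eta\langle K_{\tilde X}^{n+1}\rangle$$
is ample. The second term pulls back to $\scE$, and its contribution to \eqref{eq:lattice} is $\eta$ times the weight of a covariant. We take $\eta$ so small, depending on $k$, that it changes the class by $O(1/k)$ and the weight by at most $\|\chi\|$. The first term contributes $\delta(K+bL)-b\delta_k$ to the class. As $\bar\chi\leq0$, it remains to bound the degree of its lattice from below.

By Lemma \ref{lem:norms} (ii) with $\epsilon=1/b$, we have $A+b\phi+m\geq0$ for $m=br\|\chi\|$. By \eqref{eq:resolution}, the pair
$$\big(X\times\C,\ (1-m)X_0+\tfrac bk\operatorname{div}(s_\tau)\big)$$
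pulls back to $\scY$ with boundary $\frac bkD+\sum_F(1-m-A(v_F)-b\phi(v_F))F$. So it is sub-log canonical near $\tau=0$.

Log discrepancies are multiplied by ramification indices in finite extensions. Hence for every $u\in H^0(K+bL)$, the form $\tau^muy^{-b}\wedge d\tau/\tau$ has at most simple poles along the central fibre of the stable limit. That fibre is reduced, so $\tau^muy^{-b}$ is a regular section of the relative dualising sheaf. The lattice of the first term therefore has degree at least $-m$, as required.
\end{proof}

\subsection{Correcting the class}

The Hodge covariants provide the classes $\delta(K+bL)$. Resultants provide their negatives, and also tie the norms $\chi_i$ to $\chi$.

\begin{lemma}\label{lem:resultant}
Write $G_i=aK+bL$. There is a covariant of class $a\Lambda-\delta(G_i)+O(1/k)$ with weight at least $\frac12|\chi_i|-C\|\chi\|$.
\end{lemma}

\begin{proof}
The resultant of one section of $G_i$ and $n$ sections of $kL$ is a polynomial with values in $\langle G_i,(kL)^n\rangle$, which is non-zero exactly when the sections have no common zero \cite{KM,Zhang}. It has degree $k^nV$ in the first section, and degree $k^{n-1}G_i\cdot L^{n-1}$ in each of the others. Dividing by $k^nV$ gives a covariant of class $a\Lambda-\delta(G_i)-\nu\delta_k$, where $\nu=nG_i\cdot L^{n-1}/V$.

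Normalise the largest weights to be zero. Let $u$ be the potential on $G_i$ defined by $\chi_i$, and put $\phi=\FS(\chi)$ and $\mu=\MA(\phi)$. On a test configuration determining both potentials, general sections of the form \eqref{eq:generic-section} have no common zero near $\tau=0$. So their resultant generates the Deligne pairing there, and the weight is
$$V^{-1}(G_i,u)\cdot(L,\phi)^n+|\chi_i|+\nu\|\chi\|\ \geq\ \textstyle\int u\,d\mu-CJ(\phi)+|\chi_i|,$$
by (P3).

Fix $C_1$ with $C_1L-G_i$ ample, so that $u'=u/C_1$ is a potential for $L$. For $0<\epsilon<1$, the measure $\MA(\epsilon u')$ has mass at least $(1-\epsilon)^n$ at the trivial valuation, where $u'$ vanishes. Hence
$$E(\epsilon u')\geq\textstyle\int\epsilon u'\MA(\epsilon u')\geq n\epsilon^2\inf u'.$$
The definition of $\|\mu\|$ now gives $\int u\,d\mu\geq n\epsilon\inf u-C_1\|\mu\|/\epsilon$. Since $\inf u\geq-h^0(G_i)|\chi_i|$, we can fix $\epsilon$ so that the first term is at least $-\frac12|\chi_i|$. Finally, $\|\mu\|\leq CJ(\phi)\leq C\|\chi\|$ by Lemma \ref{lem:norms} (i).
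\end{proof}

\begin{lemma}\label{lem:any-class}
Let $\scF\in\Pic(\M)_\Q$. For every $k$ there is a covariant of class $\scF+x\Lambda+O(1/k)$ with weight at least $\sum_i|\chi_i|-C\|\chi\|$. Here $x\in\Q$ and the constants depend on $\scF$, but not on $k$.
\end{lemma}

\begin{proof}
Let $\scH_1$ parametrise members of $\M$ with a projective frame of $H^0(k_0L)$ alone. It is separated and quasi-finite over a Hilbert scheme. So for large $m$ the Pl\"ucker class $\delta(mk_0L)-m\delta(k_0L)\in\mathcal D$ is ample on $\scH_1$. Thus $\scF+\scF'$ is semiample on $\scH_1$ for some $\scF'\in\mathcal D$. A finite dimensional invariant space of generating sections gives a covariant of this class, independent of $k$, with weight at least $-C_0|\chi_1|$.

Add $2C_0+2$ times each covariant of Lemma \ref{lem:resultant}, taking $C_0$ rational. The weight now satisfies the required bound. Modulo $\Lambda$ and $O(1/k)$, the class differs from $\scF$ by a fixed element of $\mathcal D$. We cancel this by a non-negative combination of the classes $\pm\delta(K+bL)$, using Proposition \ref{prop:hodge} and Lemma \ref{lem:resultant}. This only changes the constant in front of $\|\chi\|$.
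\end{proof}

\begin{proposition}\label{prop:exact}
For $t$ small and $k\geq t^{-2}$, there is a covariant which is an immersion, has class $\gamma\Lambda$ with $\gamma=t+O(t^2)$, and has weight
$$w(x,\uchi)\geq w_0(\chi)+t^2\sum_i|\chi_i|-Ct^2\|\chi\|.$$
\end{proposition}

\begin{proof}
Start with the covariant of Proposition \ref{prop:main-covariant}, and add $2t^2$ times that of Lemma \ref{lem:any-class} for $\scF=0$. The Pl\"ucker embedding of $\scH$ is a covariant, and by Lemma \ref{lem:any-class} we can tensor it with another so that its class lies in $\scE$. Add a multiple of the result so small that the class changes by $O(t^2)$ and the weight by at most $t^2(\|\chi\|+\sum|\chi_i|)$. We now have an immersion satisfying the required inequality, with class $t\Lambda+O(t^2)$.

Choose $\scF_1,\dots,\scF_l\in\scE$ giving a basis of $\scE/\Q\Lambda$. Lemma \ref{lem:any-class} provides covariants whose classes in this quotient are $\pm\scF_j+O(1/k)$. Give those with a minus sign the coefficient $C_1t^2$, and solve for the coefficients of the others so that the total class vanishes in $\scE/\Q\Lambda$. For a large fixed integer $C_1$, and $k$ large, the solutions are positive rational numbers of size $O(t^2)$. Adding these covariants changes $\gamma$ by $O(t^2)$, and lowers the weight by at most $Ct^2\|\chi\|$.
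\end{proof}

\section{The weights of an extremal manifold}\label{sec:weights}

We need a quadratic form on tuples which agrees exactly with the Futaki-Mabuchi pairing on automorphisms. By Lagrange interpolation, there are rational numbers $a_j=O(1/k)$ such that
\begin{equation}\label{eq:interpolation}
\lim_{m\to\infty}f(m)=f(k)+\sum_{j=1}^{2n+3}a_jf(jk_0)
\end{equation}
whenever $(mN_m)^2f(m)$ is a polynomial of degree at most $2n+2$ for $m\geq k_0$. For tuples diagonal in a common basis, define
$$\hat Q(\uchi,\uchi')=Q_k(\chi,\chi')+\sum_{j=1}^{2n+3}a_jQ_{jk_0}(\chi_j,\chi'_j),$$
and write $\hat Q(\uchi)=\hat Q(\uchi,\uchi)$. This form may be indefinite. Let $\uchi_\zeta$ be the tuple defined by $\zeta\in N_\Q$. By equivariant Riemann-Roch, \eqref{eq:interpolation} applies to $Q_m(\chi_\zeta,\chi_{\zeta'})$, so $\hat Q(\uchi_\zeta,\uchi_{\zeta'})=Q(\zeta,\zeta')$.

From now on $w$ denotes the weight of the covariant of Proposition \ref{prop:exact} divided by $\gamma$, so that its class is $\Lambda$. The main result of this section is the following.

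\begin{theorem}\label{thm:weights}
Take $t$ sufficiently small, and then $k$ sufficiently large. For every extremal $x\in\scH$ and every $T$-invariant tuple $\uchi$, there is a $\zeta\in N_\Q$ with
$$w(x,\uchi)+\hat Q(\uchi,\uchi_\xi)\geq C^{-1}\|\chi-\chi_\zeta\|+\frac t4\sum_i|\chi_i-\chi_{i,\zeta}|.$$
The left hand side vanishes on the tuples $\uchi_\zeta$.
\end{theorem}

The idea is that $w_0$ bounds $t\Mab$ from above, up to small errors, while Corollary \ref{cor:uniform} bounds $\Mab_\xi$ from below. We begin by comparing a norm with its potential, following the use of Okounkov bodies in \cite{BlJ,BL}.

\subsection{Norms and potentials}

\begin{lemma}\label{lem:distribution}
Let $(X,L)$ be extremal, and let $\chi$ be an invariant norm on $H^0(kL)$ with weights in $[-kr,0]$. Put $\phi=\FS(\chi)$ and $g=E(\phi)-\bar\chi/k$. Then
$$g\geq-Cr/k,\qquad|Q_k(\chi,\chi_\xi)-Q(\phi,\xi)|\leq C|g|+Cr/k.$$
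\end{lemma}

\begin{proof}
For a subspace $U\subset H^0(kL)$, let $U_m\subset H^0(mkL)$ consist of the sections with $v(s)\geq mv(U)$ for every valuation $v$. We claim that
\begin{equation}\label{eq:volume}
\dim U/N_k\leq\liminf_m\dim U_m/N_{mk}+C/k.
\end{equation}
A flag cut out by general members of $|k_0L|$ gives a $\mathbb Z^n$-valued valuation whose values on $H^0(kL)$ lie in $[0,Ck]^n$. It takes $\dim U$ values on $U$. If $\Delta$ is their convex hull, then placing a unit cube at each value shows that $\dim U\leq\operatorname{vol}\Delta+Ck^{n-1}$. If $\operatorname{vol}\Delta>0$, the $U_m$ are the spaces of sections of the powers of a big line bundle on the normalised blowup of the base ideal of $U$. Their Okounkov body contains $\Delta$, so $\lim m^{-n}\dim U_m\geq\operatorname{vol}\Delta$ \cite{KKh}. This proves the claim.

Let $\nu_\chi$ be the joint distribution of $(x,y)=(\chi/k,\chi_\xi/k)$, and let $\nu_\phi$ be the limit measure of $\phi$ and $\xi$. Both are supported in $[-r,0]\times[-C,C]$, for a suitable lift of $\xi$. Take $U=\{\chi\geq ka,\ \chi_{\pm\xi}\geq ka'\}$. Then $U_m\subset\{\chi_\phi\geq mka,\ \chi_{\pm\xi}\geq mka'\}$, so \eqref{eq:volume} gives
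$$\nu_\chi(x\geq a,\ \pm y\geq a')\leq\nu_\phi(x\geq a,\ \pm y\geq a')+C/k.$$
Put $P(f)=\int(x+r)f\,d(\nu_\phi-\nu_\chi)$. Integrating over $a$ and $a'$ shows that $P(f)\geq-Cr/k$ for $f=1$ and for $f=C\pm y$. As $P(1)=g$, this gives the first inequality, and also $|P(y)|\leq C|g|+Cr/k$. The means of $y$ for the two measures differ by $O(1/k)$, and the second inequality follows.
\end{proof}

\subsection{The leading term}

\begin{proposition}\label{prop:leading}
Take $t$ sufficiently small, and then $k$ sufficiently large. Let $(X,L)$ be extremal, and let $\chi$ be an invariant norm with $\|\chi\|\leq\|\chi+\chi_\zeta\|$ for all $\zeta$. Then
$$w_0(\chi)+tQ_k(\chi,\chi_\xi)\geq C^{-1}t\|\chi\|.$$
\end{proposition}

\begin{proof}
We may assume that $\|\chi\|=1$ and that the largest weight is zero. Let $r$ be given by Lemma \ref{lem:norms} (ii) for $\epsilon=t^2$. Truncate $\chi$ to $\chi'=\max\{\chi,-kr\}$, with potential $\phi'=\max\{\phi,-r\}$. By that lemma,
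$$\phi'\leq\phi+t^2A,\qquad J(\phi')\leq J(\phi)\leq C.$$
Let $\mu$ be the Monge-Amp\`ere measure of the potential $\psi$ of Proposition \ref{prop:main-covariant}. It is invariant, and
\begin{equation}\label{eq:legendre}
E_{L_t}(\psi)=\|\mu\|_{L_t}+\int(\phi+tA)\,d\mu\geq\|\mu\|_{L_t}+\int\phi'\,d\mu+(t-t^2)\Ent(\mu).
\end{equation}

Let $\phi_\mu$ be the potential of $\mu$ with respect to $L$, with supremum zero. As $K+k_0L$ is ample, $(1-k_0t)\phi_\mu$ is a potential for $L_t$, and we insert it in the definition of $\|\mu\|_{L_t}$. The factor $1-k_0t$ has no effect to first order, since $\MA(\phi_\mu)=\mu$. Bounding the remainder by (P3), we obtain
\begin{equation}\label{eq:semiconvex}
\|\mu\|_{L_t}\geq\|\mu\|+tR(\phi_\mu)-Ct^2\|\mu\|.
\end{equation}
Put $d=J_\mu(\phi')$, so that $\|\mu\|\leq C(1+d)$ by (P1). Combining \eqref{eq:legendre} and \eqref{eq:semiconvex},
$$E_{L_t}(\psi)-E(\phi')\geq(t-t^2)\Mab(\phi_\mu)+d-Ct^2(1+d).$$
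By \eqref{eq:holder} and Young's inequality, for small $t$ we have
$$t|Q(\phi',\xi)-Q(\phi_\mu,\xi)|\leq Ct(d^\alpha+d)\leq d/4+Ct^{1+\alpha}.$$
We now apply Corollary \ref{cor:uniform} to $\phi_\mu$. Since $J_T(\phi')\leq C(J_T(\phi_\mu)+d)$, this gives
\begin{align*}
E_{L_t}(\psi)-E(\phi')+tQ(\phi',\xi)&\geq(t-t^2)\Mab_\xi(\phi_\mu)+d/2-Ct^{1+\alpha}\\
&\geq C^{-1}tJ_T(\phi')-Ct^{1+\alpha}.
\end{align*}

Next set $g=E(\phi')-\bar\chi'/k$ and $h=(\bar\chi'-\bar\chi)/k\geq0$, so that
$$w_0(\chi)=E_{L_t}(\psi)-E(\phi')+g+h.$$
As $\chi'\geq\chi$, we have $|Q_k(\chi',\chi_\xi)-Q_k(\chi,\chi_\xi)|\leq Ch$. Applying Lemma \ref{lem:distribution} to $\chi'$, for small $t$ we obtain
\begin{equation}\label{eq:three-terms}
w_0(\chi)+tQ_k(\chi,\chi_\xi)\geq C^{-1}t\big(J_T(\phi')+|g|+h\big)-Ct^{1+\alpha}-Cr/k.
\end{equation}

It remains to see that the three terms in brackets are not all small. Let $\zeta$ satisfy $J(\zeta\star\phi')\leq J(\phi')$. Then $J(\phi_\zeta)\leq C$ by (P1), so $\zeta$ lies in a bounded set and $E(\phi_\zeta)-\bar\chi_\zeta/k=O(1/k)$. Our hypothesis on $\chi$ gives
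$$1\leq\|\chi+\chi_\zeta\|\leq\|\chi'+\chi_\zeta\|+h=J(\zeta\star\phi')+g+h+O(1/k).$$
Taking the infimum over $\zeta$, the bracket in \eqref{eq:three-terms} is at least $1/2$ for large $k$. Since $r$ depends only on $t$, the result follows by choosing first $t$ and then $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
The vector $\hat x$ is a $T$-eigenvector, so $w(x,\uchi+\uchi_\zeta)=w(x,\uchi)+w(x,\uchi_\zeta)$. As the class of the covariant is exactly $\Lambda$, the last term is the Futaki invariant $\Mab(\phi_\zeta)=-Q(\zeta,\xi)$. The left hand side in the theorem is therefore invariant under twists, and vanishes on each $\uchi_\zeta$.

The function $\zeta\mapsto\|\chi+\chi_\zeta\|$ is proper and rational piecewise linear, so it has a rational minimum. After twisting, we may assume that Proposition \ref{prop:leading} applies. We have
$$|Q_k(\chi,\chi_\xi)|\leq C\|\chi\|,\qquad|a_jQ_{jk_0}(\chi_j,\chi_{j,\xi})|\leq C|\chi_j|/k.$$
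Since $\gamma=t+O(t^2)$, Propositions \ref{prop:exact} and \ref{prop:leading} give
$$\gamma\big(w(x,\uchi)+\hat Q(\uchi,\uchi_\xi)\big)\geq(C^{-1}t-Ct^2)\|\chi\|+(t^2-Ct/k)\sum_i|\chi_i|.$$
Dividing by $\gamma$ proves the theorem.
\end{proof}

\subsection{Uniqueness of the optimal tuple}

The extremal vector of an extremal point of $\scH$ is a rational cocharacter of $\Gamma$. We call its conjugacy class $\beta$ the \emph{type} of the point. There are finitely many types, by Corollary \ref{cor:uniform}. A tuple has type $\beta$ if its weights and multiplicities are those of $\beta$. In that case $\hat Q(\uchi)=c_\beta$, the Calabi energy of the extremal manifolds of this type.

\begin{corollary}\label{cor:kempf}
Increase $k$ if necessary. Let $x$ be extremal of type $\beta'$, and let $\uchi$ be an invariant tuple of type $\beta$ with $w(x,\uchi)\leq-c_\beta$. Then $c_{\beta'}\geq c_\beta$, and if equality holds then $\uchi=\uchi_\xi$.
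\end{corollary}

\begin{proof}
Write $w_\xi$ for the left hand side in Theorem \ref{thm:weights}, and take $\zeta$ as given there. The hypothesis rearranges to
\begin{equation}\label{eq:kempf}
w_\xi+\tfrac12\hat Q(\uchi-\uchi_\xi)\leq\tfrac12(c_{\beta'}-c_\beta).
\end{equation}
Let $q$ be the variance of the weights of $(\chi-\chi_\xi)/k$, and put $\rho=\|\chi-\chi_\zeta\|+\sum|\chi_i-\chi_{i,\zeta}|$. We must control the terms of $\hat Q$ involving the $a_j$.

The mean absolute deviation of the weights of $\chi/k$ is a seminorm, bounded both by $2\|\chi\|$ and by the standard deviation. For large $k$, its restriction to $N_\Q$ is uniformly equivalent to the Futaki-Mabuchi norm. Hence $\zeta-\xi$ has size at most $C(\rho+q^{1/2})$, and so $|\chi_j-\chi_{j,\xi}|\leq C(\rho+q^{1/2})$. Also $|\chi_j-\chi_{j,\xi}|\leq C$, as there are finitely many types. The variance of $\chi_j-\chi_{j,\xi}$ is thus at most $C(\rho+q)$.

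It follows that $\hat Q(\uchi-\uchi_\xi)\geq q-C(\rho+q)/k$. For $k$ large compared with $1/t$, the left hand side of \eqref{eq:kempf} is therefore at least a positive multiple of $\rho+q$. So $c_{\beta'}\geq c_\beta$, and equality forces $\rho=q=0$. Then $\zeta=\xi$ and $\uchi=\uchi_\xi$.
\end{proof}

\section{Constructing the strata}\label{sec:strata}

We now fix $t$ and $k$. Let $\overline\scH$ be the scheme-theoretic closure of $\scH$ in $\pr(W)$, in which $\scH$ is open. Choose a rational cocharacter $\beta$ in each type. Let $\Gamma_\beta$ be its centraliser, and $P_\beta$ the parabolic subgroup preserving its tuple of norms.

Decompose $W=\bigoplus W_j$ under $\beta$, indexed so that $w(x,\beta)$ is the largest $j$ for which $\hat x$ has a non-zero component. That component is the limit of $x$ along the test configuration defined by $\beta$. Set
$$\overline Z_\beta=\overline\scH\cap\pr(W_{-c_\beta}),\qquad\overline Z_\beta^+=\overline\scH\cap\pr(W_{\leq-c_\beta}).$$
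Then $\overline Z_\beta$ is open and closed in the fixed scheme of $\beta$, and $\overline Z_\beta^+$ is $P_\beta$-invariant.

\subsection{The centres}\label{sec:centres}

On the stack of polarised manifolds with a $\C^*$-action $\xi$, decompose $\pi_*(mL)=\bigoplus_a\scV_{m,a}$ according to the weights $a$ of $\chi_\xi$, and let $\bar a_m$ be their mean. Put
$$\Lambda_m=\frac1{m^2N_m}\sum_a(a-\bar a_m)\det\scV_{m,a}.$$
The class $(mN_m)^2\Lambda_m$ is polynomial in $m$ of degree at most $2n+2$. Indeed, the Knudsen-Mumford expansion of the associated bundle over $\pr^1$ shows that $\sum_aa\det\scV_{m,a}$ is polynomial of degree at most $n+2$. The \emph{relative CM line bundle} is $\Lambda+\lim_m\Lambda_m$.

Twist the linearisation of $\Gamma_\beta$ on $\overline Z_\beta$ by the rational character $\hat Q(\cdot,\beta)$. The Hilbert-Mumford weight becomes $w+\hat Q(\cdot,\beta)$. By \eqref{eq:interpolation}, the twisted line bundle on $\scH\cap\overline Z_\beta$ is the relative CM line bundle. Let
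$$\varpi:\overline Z_\beta^{ss}\to\overline Z_\beta/\!/\Gamma_\beta$$
be the projective quotient.

Let $E_\beta\subset\overline Z_\beta$ be the set of extremal points of type $\beta$. It is constructible, by Corollary \ref{cor:uniform}. For $x\in E_\beta$, choose a maximal torus $T$ of its stabiliser containing $\beta$. Corollary \ref{cor:kempf} then shows that $\beta$ is its extremal vector. Conversely, every extremal manifold of type $\beta$ is represented in $E_\beta$.

\begin{proposition}\label{prop:centre}
The points of $E_\beta$ are polystable. The set $Z_\beta=\varpi^{-1}\varpi(E_\beta)$ is Zariski open in $\overline Z_\beta$ and is contained in $\scH$. It consists of the points whose $\Gamma_\beta$-orbit closure meets $E_\beta$.
\end{proposition}

\begin{proof}
Let $x\in E_\beta$. After passing to a power, we regard $\hat x$ as a vector in the twisted representation. It is fixed by $T$, by the last assertion of Theorem \ref{thm:weights}. A cocharacter of the centraliser of $T$ defines an invariant tuple. By the same theorem, its twisted weight is positive unless it lies in $T$. By the Hilbert-Mumford criterion, the orbit of $\hat x$ under the centraliser of $T$ is closed. Luna's criterion \cite{Luna} then implies that $\Gamma_\beta\hat x$ is closed.

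Each fibre of $\varpi$ contains a unique closed orbit, which gives the description of $Z_\beta$. Since $\scH$ is open and invariant, it contains $Z_\beta$. By Theorem \ref{thm:deform} (ii), $Z_\beta$ contains a Euclidean neighbourhood of $E_\beta$. Being invariant, it is therefore open in the Euclidean topology. It is also constructible, and hence Zariski open.
\end{proof}

\subsection{The attracting sets}

Let $Z_\beta^+\subset\overline Z_\beta^+$ be the open subscheme of points whose limit along $\beta$ lies in $Z_\beta$. It is $P_\beta$-invariant and contained in $\scH$. The orbit closure of each of its points meets $E_\beta$.

\begin{proposition}\label{prop:immersion}
The map $\Gamma\times^{P_\beta}Z_\beta^+\to\scH$ is a locally closed immersion. Denote its image by $S_\beta$. If the closure of $S_\beta$ meets $S_{\beta'}$, then either $\beta'=\beta$ or $c_{\beta'}>c_\beta$.
\end{proposition}

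\begin{proof}
The map $m:\Gamma\times^{P_\beta}\overline Z_\beta^+\to\overline\scH$ is proper. Its fibre over $x$ is a closed subscheme of $\Gamma/P_\beta$. The points of this fibre are the tuples of type $\beta$ with $w(x,\uchi)\leq-c_\beta$.

Suppose the closure of $S_\beta$ meets $S_{\beta'}$. It then contains an extremal point $x$ of type $\beta'$. The fibre over $x$ is non-empty and projective, so it has a $T$-fixed point. Corollary \ref{cor:kempf} gives the last assertion.

Now take $x\in E_\beta$. By Corollary \ref{cor:kempf}, the fibre has exactly one $T$-fixed point, namely $\beta$. An invariant subvariety of $\Gamma/P_\beta$ of positive dimension has at least two fixed points, so the fibre is a single point.

We check that this point is reduced. A tangent vector to the fibre is an element $u$ of the nilradical of the opposite parabolic with $u\hat x\in W_{\leq-c_\beta}$. Such a $u$ strictly raises the index $j$, so $u\hat x=0$. Then $\exp(su)$ fixes $x$ for all $s\in\C$, and the curve $\exp(su)P_\beta$ lies in the fibre. This forces $u=0$.

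Since $m$ is proper, it is therefore a closed immersion over an invariant open neighbourhood of $E_\beta$. This neighbourhood contains every point whose orbit closure meets $E_\beta$, and so contains $S_\beta$. As $Z_\beta^+$ is open in $\overline Z_\beta^+$, the result follows.
\end{proof}

\subsection{The Calabi functional}

It remains to identify these strata with those of the Introduction.

\begin{proposition}\label{prop:calabi}
A point of $\scH$ represents a manifold in $\scS_c$ if and only if it lies in some $S_\beta$ with $c_\beta=c$. In that case, the test configuration defined by $\beta$ attains Donaldson's lower bound.
\end{proposition}

\begin{proof}
Let $(Y,L_Y)$ be represented in $Z_\beta^+$. It degenerates to an extremal manifold of energy $c_\beta$, so $\Cal(Y,L_Y)\leq c_\beta$. The central fibre of its test configuration has the same equivariant Hilbert polynomials as that extremal manifold. So the test configuration has Donaldson-Futaki invariant $-c_\beta$ and $L^2$-norm $c_\beta^{1/2}$. Donaldson's bound \cite{Don1} gives $\Cal(Y,L_Y)\geq c_\beta$, and equality holds.

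Conversely, suppose $(Y,L_Y)$ has an extremal limit $(X,L)$, represented by $x\in E_\beta$. We use the Kuranishi slice $\Psi$ of $(X,L)$. By completeness, $(Y,L_Y)$ is isomorphic to the fibres over a sequence of points $b_j\to0$.

Let $S_b$ be the scalar curvature of $(\omega,\Psi(b))$, and put $h=S_0-\hat S$. With the normalised $L^2$-inner product,
$$\|S_b-\hat S\|^2=c_\beta+2\langle S_b-S_0,h\rangle+\|S_b-S_0\|^2.$$
The last term is $O(|b|^4)$, as the derivative of $S_b$ vanishes at the origin. Scalar curvature is a moment map, so $\langle S_b,h\rangle$ is a Hamiltonian for the circle action generated by $\xi$. Its downward gradient flow is the complexified action, in the direction defining the destabilising test configuration.

Write $b=b^++b^0+b^-$, according to whether this flow contracts, fixes or expands each component. Then
\begin{equation}\label{eq:morse}
\|S_b-\hat S\|^2\leq c_\beta+C|b^+|^2-C^{-1}|b^-|^2+C|b|^3,
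\end{equation}
where the constants may now depend on $X$. The flow lifts to the family, so it preserves the isomorphism class of the fibre.

Suppose $b_j^-\neq0$ for infinitely many $j$. Flow $b_j$ until $|b^-|$ equals a small fixed $\epsilon$. The other components still tend to zero as $j\to\infty$. So \eqref{eq:morse} gives
$$\Cal(Y,L_Y)\leq c_\beta-C^{-1}\epsilon^2+C\epsilon^3<c_\beta,$$
a contradiction. Hence $b_j^-=0$ for large $j$.

Equivariant frames define a circle-equivariant holomorphic map $f$ from the integrable locus to $\scH$, with $f(0)=x$. It commutes with the flow, so the limit of $f(b_j)$ along $\beta$ is $f(b_j^0)$. This is a $\beta$-fixed point close to $x$, and so lies in $Z_\beta$ by Proposition \ref{prop:centre}. Thus $f(b_j)\in Z_\beta^+$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{intro:strata} and \ref{intro:moduli}]
By Proposition \ref{prop:centre}, $\scZ_c$ is the disjoint union of the open substacks $[Z_\beta/\Gamma_\beta]$ with $c_\beta=c$. The stack of test configurations with central fibre in $[Z_\beta/\Gamma_\beta]$ is $[Z_\beta^+/P_\beta]$ \cite[Section 1.4]{HL}. Propositions \ref{prop:immersion} and \ref{prop:calabi} give parts (i) and (iii) of Theorem \ref{intro:strata}, and all the assertions of (ii) about test configurations.

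The set $Z_\beta$ is open and saturated. So $\varpi(Z_\beta)$ is an open subscheme of a projective scheme, and is a good moduli space for $[Z_\beta/\Gamma_\beta]$. The relative CM line bundle descends to an ample $\Q$-line bundle on it. Let $\mathsf M_c$ be the disjoint union of these schemes.

Its closed points are the $\Gamma_\beta$-orbits in the sets $E_\beta$. If $x$ and $gx$ both lie in $E_\beta$, with $g\in\Gamma$, then $g\in P_\beta$ by Proposition \ref{prop:immersion}. Taking the limit along $\beta$ replaces $g$ by an element of $\Gamma_\beta$. So these orbits are exactly the isomorphism classes of extremal manifolds, which proves Theorem \ref{intro:moduli}.

Finally, passing to the central fibre defines a morphism $\scS_c\to\scZ_c\to\mathsf M_c$. It takes the same value on a manifold and on any extremal limit of it, as the latter is a specialisation within $\scS_c$. Hence the extremal limit is unique.
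\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:fibrations}]
The first assertion follows from Theorem \ref{intro:strata} (i). If the energy is constant, then since $B$ is reduced its map to $\M$ factors through the locally closed substack $\scS_c$. By Theorem \ref{intro:strata} (iii), we obtain a family of test configurations over $B$. By uniqueness, each of them is the product test configuration of an extremal vector field. Their central fibres form $\pi_0$, and so define a morphism $B\to\scZ_c$. Composing with $\scZ_c\to\mathsf M_c$ gives $q$, and the remaining assertions follow from Theorem \ref{intro:moduli}.
\end{proof}

\end{document}
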